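\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}

\title{Enumeration of intersection graphs of $t$-intersecting curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A family of curves in the plane is \emph{$t$-intersecting} if no two of its members share more than $t$ points. We prove that, for all fixed $t$ and $\eps>0$, there are at most $2^{O(n^{3/2+\eps})}$ intersection graphs of $n$ labelled $t$-intersecting curves. The curves need not be monotone. In the earlier bounds, the exponent of $n$ tends to $2$ as $t$ grows. A construction shows that $3/2$ is the best exponent that works for every $t$. The upper bound comes from a structure theorem: the edges of such a graph can be covered by complete bipartite subgraphs so that each vertex is used $O(n^{1/2+\eps})$ times. It also follows that $n$ $t$-intersecting curves have $O(n^{3/2+\eps})$ touching pairs.
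\end{abstract}

\section{Introduction}

By a \emph{curve} we mean a simple arc in the plane. Joining two members of a family of curves whenever they share a point gives the \emph{intersection graph} of the family, and the graphs that arise in this way are the \emph{string graphs}. A family is \emph{$t$-intersecting} if any two of its members share at most $t$ points. Its intersection graph is then a string graph \emph{of rank $t$}. The $1$-intersecting families are known as \emph{pseudo-segments}. A curve is \emph{$x$-monotone} if it is the graph of a continuous function on an interval.

Pach and T\'oth \cite{PT} proved that there are $2^{(3/8+o(1))n^2}$ string graphs on $n$ labelled vertices, and that only $2^{o(n^2)}$ of them have rank $t$, for any fixed $t$. For $t=1$, Kyn\v{c}l \cite{K} lowered the latter bound to $2^{O(n^{3/2}\log n)}$. Fox, Pach, and Suk \cite{FPS} showed that for $x$-monotone pseudo-segments the count lies between $2^{\Omega(n^{4/3})}$ and $2^{O(n^{4/3}\log^2n)}$. These arguments rely on the fact that the way two pseudo-segments are routed around the endpoints decides whether they cross. This fails for $t\geq 2$, where two curves may meet only in a tiny lens. To our knowledge, the best bound for $t\ge 2$ has been the one that follows from bounded VC-dimension \cite{PT,AMY,FPS}. It has the form $2^{O(n^{2-c})}$, where $c=c(t)$ tends to $0$ as $t$ grows. Our main result is that the exponent does not deteriorate with $t$.

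\begin{theorem}\label{upper}
For all fixed $t$ and $\eps>0$, there are at most $2^{O(n^{3/2+\eps})}$ labelled $n$-vertex string graphs of rank $t$.
\end{theorem}

No smaller exponent works for all $t$. Two curves \emph{touch} if they have exactly one common point, they do not cross there, and no third curve passes through it.

\begin{theorem}\label{lower}
For every $\eps>0$ there is a $t$ such that $n$ $t$-intersecting $x$-monotone curves can have $\Omega(n^{3/2-\eps})$ touching pairs. Moreover, there are $2^{\Omega(n^{3/2-\eps})}$ labelled $n$-vertex intersection graphs of such families.
\end{theorem}

We derive Theorem \ref{upper} from a structural statement. A \emph{biclique cover} of a graph is a collection of complete bipartite subgraphs, not necessarily induced, which together contain every edge.

\begin{theorem}\label{cover}
For all fixed $t$ and $\eps>0$, every $n$-vertex string graph of rank $t$ has a biclique cover in which each vertex lies in $O(n^{1/2+\eps})$ bicliques.
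\end{theorem}

For algebraic arcs of bounded degree, covers of total size $O(n^{3/2+\eps})$ were found by Chan, Cheng, and Zheng \cite{CCZ}. Such arcs can be cut into roughly $n^{3/2}$ pseudo-segments \cite{SZahl}. This route is closed for general curves: already for $t=3$, a grid with a small triple crossing at each node needs $\Omega(n^2)$ cuts.

Label each vertex by the list of bicliques containing it, together with its side in each. Since $\eps$ is arbitrary, this gives the following corollary. Theorem \ref{upper} follows from it at once, as the $n$ labels determine the graph.

\begin{corollary}\label{labels}
The vertices of an $n$-vertex string graph of rank $t$ can be given labels of $O(n^{1/2+\eps})$ bits so that the adjacency of two vertices can be decided from their labels alone.
\end{corollary}

Keszegh and P\'alv\"olgyi \cite{KP} showed that $n$ $t$-intersecting curves have $O(n^{2-1/(t+3)})$ touching pairs. For $t=1$, Ackerman and Keszegh \cite{AK} recently improved this to $O(n^{5/3})$. The bound $O(n^{3/2})$ is known for pseudo-circles \cite{JJMT} and for algebraic curves of bounded degree \cite{ESZ}. If a family has $T$ touching pairs, then any subset of them can be pulled apart locally, which produces $2^T$ different graphs. So Theorem \ref{upper} yields the following.

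\begin{corollary}\label{touch}
For all fixed $t$ and $\eps>0$, every $t$-intersecting family of $n$ curves has $O(n^{3/2+\eps})$ touching pairs.
\end{corollary}

By Theorem \ref{lower}, the exponents in Theorem \ref{cover} and in both corollaries are also the best ones that hold for every $t$.

Call two drawings of a graph \emph{weakly isomorphic} if the same pairs of edges share an interior point. Shortening each edge slightly at both ends and applying Theorem \ref{upper}, we obtain one more consequence.

\begin{corollary}
Up to weak isomorphism, a graph with $m$ edges has at most $2^{O(m^{3/2+\eps})}$ drawings whose edges are $t$-intersecting. In particular, $K_n$ has at most $2^{O(n^{3+\eps})}$ such drawings.
\end{corollary}

To prove Theorem \ref{cover}, we show that a suitably densest set of crossing pairs always has a constant fraction of its members in a single biclique. We pick a random pair, call its curves red and blue, and zoom in on their crossing point in many stages. At each stage, the red curve reports which of many small test cells it meets. This nearly tells the blue curve where the crossing is. From then on the blue curve can be treated like a point, and planar partitions handle points efficiently. One report is far too expensive to pay for one stage. However, the tests of different stages are essentially disjoint, so by a VC-dimension argument all the reports together cost about as much as one. We measure the cost by entropy, in the manner of internal and external information in communication complexity \cite{BBCR}.

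Section \ref{seclow} contains the construction for Theorem \ref{lower}. Section \ref{sectools} collects three planar lemmas, which Section \ref{secstable} applies to random crossing pairs. Theorem \ref{cover} is proved in Section \ref{secmain}, and Section \ref{secrem} lists some open problems. Logarithms are to base $2$.

\section{Proof of Theorem \ref{lower}}\label{seclow}

As in the lower bound of \cite{FPS}, we create many contacts that can be switched on and off independently. In place of lines we use the following functions. Fix integers $d,K\geq 2$, and order $\{0,\ldots,K-1\}^h$ lexicographically. For a real polynomial $p$, let
$$f_p(x)=\sum_{j=1}^h p(j)(4K)^{h-j}x_j .$$

\begin{lemma}\label{signs}
There is an $s=s(d,K)$, independent of $h$, with the following property. For every nonzero $p$ of degree at most $d$, the domain splits into at most $s$ intervals, each of which is a single point or an interval on which $f_p$ has constant nonzero sign.
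\end{lemma}

\begin{proof}
Call $j$ \emph{bad} if a complex root of $p$ lies within distance $2d$ of $j$, and \emph{good} otherwise. At most $b=d(4d+1)$ indices are bad. If $j$ is good and $i>j$, then
$$|p(i)|\leq \Big(1+\frac{i-j}{2d}\Big)^d|p(j)|\leq 2^{i-j}|p(j)|.$$
Hence the coefficients $c_j=p(j)(4K)^{h-j}$ satisfy $(K-1)\sum_{i>j}|c_i|<|c_j|$ for good $j$.

A \emph{$j$-block} is an interval obtained by fixing $x_1,\ldots,x_j$. Let $u_j$ be the largest number of parts needed to split a $j$-block as required. Clearly $u_h=1$ and $u_{j-1}\leq Ku_j$. If $j+1,\ldots,j'$ are all good, then $p$ has the same sign at these indices. By the inequality above, the values of $f_p$ on the $j'$-blocks inside a $j$-block then span disjoint intervals, which appear in monotone order. At most one of them contains $0$, so $u_j\leq u_{j'}+2$. There are at most $b+1$ runs of good indices, and thus $u_0\leq K^b(2b+3)$.
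\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $N=K^{\lceil 2h/d\rceil}$, and choose $K^{2h}$ polynomials of degree less than $d$ with coefficients in $\{0,\ldots,N-1\}$. The functions $f_p$ take integer values in $[0,M)$, where $M=dh^dN(4K)^h$. Identify their domain with $1,\ldots,K^h$ in order. Draw the horizontal segment $[x,x+1/2]\times\{y\}$ for each $x$ in the domain and each integer $y\in[0,M)$. Give the polynomials distinct numbers $u_p\in(0,1/2)$, and for each $p$ draw the polygonal curve through the points
$$(x,f_p(x)+u_p),\quad (x+u_p,f_p(x)),\quad (x+1/2,f_p(x)+u_p)\qquad (x=1,\ldots,K^h).$$
It touches one horizontal segment for each $x$ and misses the others.

Consider the curves of $p$ and $p'$, and apply Lemma \ref{signs} to $p-p'$. Over $[x,x+1/2]$ the curves meet at most four times, and only if $f_{p-p'}(x)=0$. Over $[x+1/2,x+1]$ they meet at most once, and only if $x$ and $x+1$ lie in different parts. So the family is $5s$-intersecting.

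There are $K^{3h}$ touching pairs of a curve and a segment. If $d$ and $K$ are large in terms of $\eps$, then the family has $K^{2h}+K^hM\leq K^{(2+\eps)h}$ members for all large $h$. Given $n$, take the largest $h$ with $K^{(2+\eps)h}\le n$ and add isolated segments. Then $K^{3h}=\Omega(n^{3/2-\eps})$. Any set of the $K^{3h}$ contacts can be removed by slightly raising the corresponding corners, which gives $2^{K^{3h}}$ graphs.
\end{proof}

\section{Tools from planar topology}\label{sectools}

From now on $t$ is fixed, and implicit constants may depend on it. A family is \emph{generic} if its curves are polygonal and every common point is a proper crossing of exactly two curves, interior to both.

It suffices to consider generic families. Indeed, the union of the curves is a plane graph, which can be redrawn with polygonal edges. In a small disk around a common point, give each curve through that point a short segment, so that these segments are in general position and cross pairwise. Reroute the curve through its segment as a simple path with at most three edges. This keeps the intersection graph and replaces $t$ by $9t$.

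Given a generic $t$-intersecting family, we make its union connected by adding pairwise disjoint auxiliary arcs. Each one joins two different components, ends at points that are neither crossings nor endpoints, and otherwise avoids the curves. We treat these arcs as further curves, always of weight $0$. Let $\Gamma$ be the resulting connected plane multigraph, whose vertices are the crossings and the endpoints. Its degrees are at most $4$.

A \emph{cell} is a set of vertices that induces a connected subgraph of $\Gamma$. A curve \emph{meets} a cell if it has a vertex in it. A \emph{piece} of a curve in a cell is a maximal subpath of the curve with all its vertices in the cell, prolonged very slightly along the curve at both ends where possible. Pieces in disjoint cells are disjoint.

We use the Sauer--Shelah lemma \cite{Sa,Sh}: a set system on $N$ elements that shatters no $d+1$ elements has at most $(N+1)^d$ members. The next lemma is close to the VC-dimension bound in \cite{PT}. It rests on the $K_5$ obstruction that goes back to Sinden \cite{Si}.

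\begin{lemma}\label{vc}
There is a $D=D(t)$ such that for any pairwise disjoint cells $Q_1,\ldots,Q_N$, the sets $\{j: C\text{ meets }Q_j\}$ take at most $(N+1)^D$ values as $C$ ranges over the curves.
\end{lemma}

\begin{proof}
Take any $m$ curves. Their vertices split into at most $3tm^2$ disjoint cells $U_i$, namely their mutual crossings and the paths that remain. No five of the $U_i$ are shattered by the $Q_j$. Otherwise, each two of the five are joined inside a cell $Q_j$ that avoids the other three, and $\Gamma$ has a $K_5$-minor. Hence the $Q_j$ meet the $m$ curves in at most $(3tm^2+1)^4$ different subsets. Fix $m=m(t)$ for which this is less than $2^m$.

Suppose that $2^m$ of the $Q_j$ are shattered by the curves. Index them by the subsets of $[m]$, and for each $i\in[m]$ choose a curve meeting exactly those whose index contains $i$. The cells meet these $m$ curves in all $2^m$ subsets, a contradiction. So we may take $D=2^m$.
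\end{proof}

Next we need a weighted partition into connected cells. The proof combines the packing argument behind spanning trees with low crossing number \cite{W} with the fundamental cycles of Lipton and Tarjan \cite{LT}. Related tools for curves appear in \cite{K,SZ}.

\begin{lemma}\label{partition}
Give the curves nonnegative weights $w(C)$, with sum $W$ and maximum $w_0$. Let $X$ be the sum of $w(C)w(C')$ over all crossing points, where $C$ and $C'$ are the curves crossing there. Let $R$ be a cell with a probability distribution on its vertices, and let $r\geq 2$ be an integer. Then $R$ can be partitioned into at most $5r$ cells, each of which has probability at most $1/r$ or is a single vertex, so that
$$\sum_C w(C)\partial(C)=O\big((W+\sqrt{rX})\log r+rw_0\big).$$
Here $\partial(C)$ is the number of edges of $C$ that join two different cells of the partition.
\end{lemma}

\begin{proof}
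Give each edge of $\Gamma$, and its dual edge, the weight of its curve as its length. This defines a distance between faces. Let $\ell(C)$ be the sum, over the vertices that $C$ shares with another curve, of the weight of that other curve. Then $\sum_C w(C)\ell(C)=2X$. The closed walk around $C$ has length at most $2\ell(C)$ and visits all faces incident to $C$.

We first show that any two faces are at distance at most $3tW$. Take a shortest path $C_1,\ldots,C_m$ in the intersection graph from a curve incident to the first face to a curve incident to the second. Every curve meets at most three of the $C_i$ other than itself, so the distance is at most $\sum_i\ell(C_i)\leq 3tW$.

Now take $k\geq2$ faces at pairwise distances greater than $4\eta$. For each such face $x$, let $\mathcal N(x)$ consist of the curves incident to a face at distance less than $\eta$ from $x$. Apply the previous paragraph with the weights outside $\mathcal N(x)$ set to $0$. We get a dual path from $x$ to another of the $k$ faces, of modified length at most $3t\,w(\mathcal N(x))$. Until it reaches distance $\eta$ from $x$, it crosses only curves of $\mathcal N(x)$. Hence $w(\mathcal N(x))\geq \eta/(3t)$. The walk around a curve $C$ shows that $C$ lies in at most $1+\ell(C)/\eta$ of the sets $\mathcal N(x)$. Therefore
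$$k\leq 3t\,(W/\eta+2X/\eta^2).$$
Both bounds also hold for the faces of the induced subgraph $\Gamma[R]$, since deleting edges and vertices only shortens distances. We work in the dual of $\Gamma[R]$.

We may assume that $W>0$. Let $\eta_i=3tW2^{-i}$, and let $m=O(\log r)$ be the first index with $\eta_m\leq\sqrt{X/r}+W/r$. For $1\leq i\leq m$, choose a maximal set $N_i$ of faces at pairwise distances greater than $\eta_i$. Starting from one face, grow a tree by attaching the members of $N_1,N_2,\ldots,N_m$ in turn along shortest paths. Each member of $N_i$ adds length at most $2\eta_i$, so this \emph{core} has length
$$O\Big(\sum_{i=1}^m(W+X/\eta_i)\Big)=O(W\log r+\sqrt{rX}).$$
Extend the core by a shortest-path forest to a spanning tree $T^*$ of the dual. Every face is joined to the core by a path of $T^*$ of length at most $\eta_m$. The edges of $\Gamma[R]$ whose duals are not in $T^*$ form a spanning tree $T$ of $\Gamma[R]$.

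Root $T$. Repeatedly remove a minimal full subtree of probability greater than $1/r$, and split it into its root and at most four branches. This happens fewer than $r$ times. Together with the remainder of $T$, we obtain at most $5r$ cells of the required kind, by deleting fewer than $5r$ edges from $T$. An edge joining two different cells lies in the fundamental cut of a deleted edge $f$. That cut is dual to the cycle formed by $f^*$ and a path of $T^*$. Outside the core, this cycle has length at most $w_0+2\eta_m$. Summing over $f$ and adding the length of the core gives the bound.
\end{proof}

Suppose that finitely many points of an arc are colored. An uncolored point is \emph{anchored} if it lies on a subarc whose ends have two different colors, and whose interior has no point of either of these two colors.

\begin{lemma}\label{anchor}
If each color is used at most $t$ times, then the uncolored points that are not anchored lie in at most $(t+1)e^{t+1}$ components of the arc minus the colored points.
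\end{lemma}

\begin{proof}
We may assume that some point is colored. Let $p$ be uncolored and not anchored. For a color $c$, let $I_c(p)$ be the component containing $p$ after the points of color $c$ are removed. For $c\neq c'$, all colored ends of $I_c(p)\cap I_{c'}(p)$ have the same color, so one of the two intervals properly contains the other. Thus $p$ defines a linear order on the colors, in which the colors preceding $c$ are those that occur in $I_c(p)$. If $c$ is first, then $I_c(p)$ is the component of $p$ in the statement. For each $c$ there are at most $t+1$ possible intervals $I_c(p)$. It remains to show that at most $e^{t+1}$ colors can be first.

Take $k$ such orders with distinct first colors, and restrict them to these $k$ colors. An initial segment is determined by its last color $c$ and by $I_c(p)$, so there are at most $(t+1)k$ different nonempty initial segments. A set of size $j$ is an initial segment of at most $j$ of the orders, so there are at least $k/j$ initial segments of size $j$. Hence $\sum_{j\leq k}1/j\leq t+1$.
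\end{proof}

\section{Random crossing pairs}\label{secstable}

Consider a generic $t$-intersecting family of red and blue curves. A \emph{system} is a probability distribution $P$ on a set of crossing red--blue pairs, with one crossing point marked for each pair. We write $(F,G)$ for the random pair, with $F$ red and $G$ blue, and $p$ for its marked point. The distributions of $F$ and $G$ are $\mu$ and $\nu$. For an event $E$, the conditioned system is $P_E$.

A \emph{biclique} is a product $A\times B$ of a red set and a blue set in which all pairs intersect. The system is \emph{$q$-diffuse} if every biclique has probability at most $q$. A curve and its neighbors form a biclique, so in that case each single curve has probability at most $q$.

A \emph{variable} is a function of the pair $(F,G)$. We write $H$ for Shannon entropy, whose basic properties can be found in \cite{CT}, and put
$$\cost(Y)=H(Y\mid F)+H(Y\mid G).$$
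The system is \emph{$\lambda$-stable} if $H(Y)\leq\lambda\cost(Y)$ for every variable $Y$.

\begin{lemma}\label{stable}
Let $\lambda\geq1$.
\begin{enumerate}
\item[(i)] Every system has a variable $Y$ with $H(Y)\geq\lambda\cost(Y)$ such that conditioning on any value of $Y$ gives a $\lambda$-stable system.
\item[(ii)] If $P$ is $\lambda$-stable, then in $P_E$ every variable satisfies $H(Y)\leq\lambda\cost(Y)+2\lambda/P(E)$.
\item[(iii)] If $P$ is $\lambda$-stable and $P(A\times B)\geq\kappa\max\{\mu(A),\nu(B)\}>0$, then $\mu(A)\geq(\kappa/e)^{2\lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $Y$ to maximize $H(Y)-\lambda\cost(Y)$. A constant variable gives $0$. If some value of $Y$ gave an unstable system, then by the chain rule, refining $Y$ on that value would increase the maximum.

For (ii), give $Y$ a new constant value outside $E$. In $P$, this variable has entropy at least $P(E)$ times the entropy of $Y$ in $P_E$. Its cost is at most $2$ plus $P(E)$ times the cost of $Y$ in $P_E$.

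For (iii), let $Y$ be the indicator of $A\times B$, and let $u=P(A\times B)\le\mu(A)$. Then $H(Y)\geq u\log(1/u)$. By concavity, $H(Y\mid F)\leq u\log(e\mu(A)/u)\leq u\log(e/\kappa)$, and likewise for $G$. Hence $\log(1/u)\leq 2\lambda\log(e/\kappa)$.
\end{proof}

\subsection{Disjoint blue curves}

The next lemma is the source of the exponent $3/2$, through the condition $\lambda<2$.

\begin{lemma}\label{disjoint}
For every $1\le\lambda<2$ and $\xi>0$ there is a $q>0$ with the following property. Let $P$ be $\lambda$-stable and $q$-diffuse. Let $Z$ be a function of $G$ such that blue curves with different values of $Z$ are disjoint. Then the values of $Z$ that have probability at most $q$ have total probability at most $\xi$.
\end{lemma}

\begin{proof}
Suppose that the event $E$ that $Z$ takes such a value has probability greater than $\xi$. We choose $r$ large, then $m$ large, and then $q$ small. In this proof, $o(1)$ refers to $q\to0$. Condition on $E$, or on any subevent whose probability is bounded below independently of $q$. Then every biclique has probability $o(1)$, and two independent blue curves meet or coincide with probability $o(1)$.

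Sample $r$ independent red curves from $P_E$, and color the points at which $G$ crosses them by the corresponding curves. Let $G^\circ$ be the component containing $p$ of $G$ minus the colored points, or the empty set if $F$ was sampled. A further independent red curve meets $G^\circ$ only if, in one of the two directions from $p$, it is met strictly before all sampled curves. By symmetry, this has probability at most $2/(r+1)$. Fix a sample for which the probability is at most $2/r$. The curve $F$ belongs to the sample with probability $o(1)$, so one of the following cases occurs.

\medskip
\noindent\emph{Case 1. The event $E_1\subset E$ that $F$ is not sampled and $p$ is not anchored has $P_E(E_1)\geq1/3$.}
We work in $P_{E_1}$. Lemma \ref{anchor} gives $H(G^\circ\mid G)=O(1)$, and an independent red curve meets $G^\circ$ with probability at most $18/r$. Form a new family from the red curves, weighted by their probabilities, and the slightly shortened arcs $G^\circ$, weighted by $\sqrt r$ times their probabilities. Then
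$$W=1+\sqrt r,\qquad w_0=o(1),\qquad X\leq t\big(1+18/\sqrt r+o(1)\big).$$
Apply Lemma \ref{partition} to the whole graph of this family, with the distribution of $p$. Let $Y$ be the cell containing $p$. Then $H(Y)\geq\log r$ and $\sum_C w(C)\partial(C)=O(\sqrt r\log r)$. A curve $C$ meets at most $1+\partial(C)$ cells. So on average $F$ meets $O(\sqrt r\log r)$ cells and $G^\circ$ meets $O(\log r)$ cells. By Jensen's inequality,
$$\cost(Y)\leq\tfrac12\log r+O(\log\log r).$$
Since $\lambda<2$, this contradicts Lemma \ref{stable}(ii) for large $r$.

\medskip
\noindent\emph{Case 2. With $P_E$-probability at least $1/3$, the curve $F$ is not sampled and $p$ is anchored.}
Choose the most likely pair of anchoring curves, and remove from both of them tiny neighborhoods of their mutual crossings. By the pigeonhole principle, we obtain disjoint closed subarcs $\alpha,\alpha'$ of sampled curves and an event $E_2\subset E$ with $P_E(E_2)=\Omega(r^{-2})$, on which $p$ lies on a subarc $\gamma$ of $G$ that joins $\alpha$ to $\alpha'$ and otherwise avoids them. Given $G$, there are at most $2t+1$ possibilities for $\gamma$.

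On the sphere, the complement of $\alpha\cup\alpha'$ is an annulus. Draw $m+2$ independent copies of $\gamma$ from $P_{E_2}$. They are pairwise disjoint with probability $1-o(1)$. In that case they are cyclically ordered, and the last two are adjacent with probability $2/(m+1)$. By Markov's inequality, we can fix $m$ disjoint arcs that cut the annulus into $m$ strips, so that $\gamma$ lies inside a strip with probability $1-o(1)$, and two independent copies of $\gamma$ lie in the same strip with probability at most $3/m$. Let $Y$ be the strip containing $\gamma$.

A red curve that traverses a strip from one side to the other, within the annulus, meets every arc $\gamma$ inside that strip. So the pairs in which $F$ traverses the strip $Y$ are covered by $m$ bicliques. Discard them, along with the pairs for which $Y$ is undefined. What remains is an event $E_3$ with $P_{E_2}(E_3)=1-o(1)$, on which $H(Y)\geq\log(m/4)$.

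The curve $F$ has at most $2t+1$ components in the annulus. Lifted to the universal cover, each component meets a run of consecutive strips and traverses all of them except possibly the first and the last. So on $E_3$, the variable $Y$ takes at most $4t+2$ values for each $F$, and at most $2t+1$ values for each $G$. Thus $\cost(Y)=O(1)$, which contradicts Lemma \ref{stable}(ii) when $m$ is large in terms of $r$ and $\xi$.
\end{proof}

\subsection{Locating the crossing point}

In a stable system, $F$ and $G$ come close to each other in only a bounded number of places.

\begin{lemma}\label{locate}
For every $\Lambda\geq1$ there are constants $k$ and $c$ such that the following holds for all sufficiently large integers $L$. Let $P$ be $\Lambda$-stable and $2^{-cL}$-diffuse. Let $\mathcal Z$ be a family of at most $10^L$ disjoint cells whose union contains $p$ with probability $1$. Suppose that the expected total number of pieces of $F$ and $G$ in these cells is at most $11^L$.

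Then there is a family $\mathcal Q$ of at most $2^{cL}$ disjoint cells, each contained in a member of $\mathcal Z$, with the following property. With probability at least $1-3/L$, the cells of $\mathcal Q$ met by both $F$ and $G$ lie in at most $k$ members of $\mathcal Z$, and one of these cells contains $p$.
\end{lemma}

\begin{proof}
Let $M=12^L$, $\eta=2^{-c_1L}$ and $r=(M/\eta)^4$, where the integer $c_1$ will be chosen later. Take $c$ so that $5r10^L\leq2^{cL}$. Partition each $z\in\mathcal Z$ of positive probability by Lemma \ref{partition}, using the parameter $r$, the distribution of $p$ given $p\in z$, and the weights $\mu$ on the red curves and $0$ on the blue ones. As $P$ is $(1/r)$-diffuse, each part contains $p$ with probability at most $1/r$. The expected number of parts met by $F$ is at most
$$11^L+10^L\cdot O(\sqrt r\log r)\leq M\sqrt r\log r.$$
Let $\mathcal Q$ consist of the parts that $F$ meets with probability at most $\eta$. The other parts contain $p$ with total probability at most $M\log r/(\eta\sqrt r)\leq1/L$.

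For a pair $\omega=(F,G)$ and $z\in\mathcal Z$, let $\mathcal S_z(\omega)$ be the set of cells of $\mathcal Q$ inside $z$ that both curves meet. Put $k_1=3(2t+1)^2$, $k_2=128k_1$ and $k=k_2+t$. With probability at least $1-1/L$, both curves have at most $M$ pieces. So suppose, for a contradiction, that with probability greater than $1/L$ they have at most $M$ pieces and $\mathcal S_z(\omega)\neq\emptyset$ for more than $k$ cells $z$. For each such pair, choose $k_2$ of these cells $z$ in which $F$ and $G$ do not cross.

A \emph{flank} of a curve is one of its pieces together with one of the two sides. Number the flanks of each curve arbitrarily. For a chosen $z$ and each $Q\in\mathcal S_z(\omega)$, take a shortest path in $Q$ from $F$ to $G$, and call it a \emph{hair}. It meets $F\cup G$ only at its two ends. Its \emph{type} is the pair of numbers of the flanks at which it ends. Let $\mathcal H_z(\omega)\subset\mathcal S_z(\omega)$ consist of the cells whose hairs have the most common type, so that $|\mathcal H_z(\omega)|\geq|\mathcal S_z(\omega)|/(4M^2)$.

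Record the chosen cells $z_1,\ldots,z_{k_2}$, and for each of them the most common type and the number $\lceil\log|\mathcal S_{z_i}(\omega)|\rceil$. For large $L$ there are at most $(4M^4)^{k_2}$ records. Hence some record defines an event $E$ with $P(E)\geq2^{-c_2L}$, where $c_2$ depends only on $t$. For $\omega,\omega'\in E$, write $\omega\to_i\omega'$ if both curves of $\omega'$ meet every cell of $\mathcal H_{z_i}(\omega)$.

\begin{claim}\label{hairs}
If $\omega,\omega'\in E$ have a curve in common, then for all but at most $k_1$ indices $i$ we have $\omega\to_i\omega'$ or $\omega'\to_i\omega$.
\end{claim}

By symmetry, let $\omega=(F,G)$ and $\omega'=(F',G)$ with $F\ne F'$. For each exceptional index $i$ there is a hair $g_i$ from $F$ to $G$ in a cell that $F'$ misses, and a hair $g_i'$ from $F'$ to $G$ in a cell that $F$ misses. They end on the same flank of $G$ in $z_i$, and all these hairs are pairwise disjoint. Each of $F\setminus(F'\cup G)$ and $F'\setminus(F\cup G)$ has at most $2t+1$ components. If there are more than $k_1$ exceptional indices, then for four of them the $g_i$ start on one component $\phi$ and the $g_i'$ start on one component $\phi'$. Slitting the sphere along $G$ gives a disk, and the four flanks are disjoint arcs of its boundary. Call the indices $1,2,3,4$ in cyclic order. Then $g_1\cup\phi\cup g_3$ and $g_2'\cup\phi'\cup g_4'$ contain disjoint paths in the disk with alternating ends. This is impossible, which proves the claim.

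\medskip
In $P_E$, draw two pairs that are conditionally independent given their blue curve, and two that are conditionally independent given their red curve. By Claim \ref{hairs}, there is an $i$ which is exceptional with probability at most $2k_1/k_2=1/64$ in each of the two experiments. Fix this $i$.

Call $\omega\in E$ \emph{weak at $G$} if $\omega\to_i\omega'$ holds with probability less than $1/16$ for a random $\omega'\in E$ with the same blue curve. Given $G$, let $x$ be the probability of the weak pairs, and let $y$ be the probability that $i$ is exceptional. Drawing two weak pairs shows that $x^2\leq x/8+y$, so $x\leq1/8+\sqrt y$. On averaging, the pairs that are weak at $G$ have $P_E$-probability at most $1/4$. The same holds at $F$. So at least half of $E$ is weak at neither curve.

Let $s$ be the power of two with $s/2<|\mathcal S_{z_i}(\omega)|\leq s$ on $E$. For $Q\in\mathcal Q$ inside $z_i$, set
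$$A_Q=\{F: P_E(Q\in\mathcal S_{z_i}\mid F)\geq1/16\},\qquad B_Q=\{G: P_E(Q\in\mathcal S_{z_i}\mid G)\geq1/16\},$$
using only curves that occur in $E$. Every curve lies in at most $16s$ of these sets. A pair that is weak at neither curve lies in $A_Q\times B_Q$ for every $Q\in\mathcal H_{z_i}(\omega)$. Consequently,
$$\sum_Q\big(\mu(A_Q)+\nu(B_Q)\big)\leq32s\qquad\text{and}\qquad\sum_QP(A_Q\times B_Q)\geq\frac{P(E)}2\cdot\frac{s}{8M^2}.$$
So some $Q$ satisfies the hypothesis of Lemma \ref{stable}(iii) with $\kappa=2^{-c_2L}/(512M^2)$. Every curve in $A_Q$ meets $Q$, and hence $\eta\geq\mu(A_Q)\geq(\kappa/e)^{2\Lambda}$. This is false for large $L$ if $c_1>2\Lambda(c_2+9)$.
\end{proof}

\section{Biclique covers of string graphs of rank $t$}\label{secmain}

The following statement is the main step toward Theorem \ref{cover}.

\begin{theorem}\label{dense}
For every $1/2<\beta<1$ there is a $\delta=\delta(t,\beta)>0$ with the following property. If a system satisfies
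\begin{equation}\label{expand}
P(A\times B)\leq8\big(\mu(A)\nu(B)^\beta+\mu(A)^\beta\nu(B)\big)
\end{equation}
for all red sets $A$ and blue sets $B$, then some biclique has probability greater than $\delta$.
\end{theorem}

Fix $\theta$ and $\lambda$ with
$$1/\beta-1<\theta<\lambda-1<1.$$
For a variable $Y$, let $h_Y$, $a_Y$ and $b_Y$ be the random quantities $-\log P(Y)$, $-\log P(Y\mid F)$ and $-\log P(Y\mid G)$, evaluated at the actual pair. Their expectations are $H(Y)$, $H(Y\mid F)$ and $H(Y\mid G)$. Below, constants in $O(\cdot)$ depend only on $t,\beta,\theta,\lambda$.

\begin{lemma}\label{pointwise}
Under (\ref{expand}), for every variable $Y$, the positive part of $h_Y-a_Y-b_Y-\theta\max\{a_Y,b_Y\}$ has expectation $O(1)$.
\end{lemma}

\begin{proof}
Fix a value $y$ and integers $k,l\geq0$, and put $m=\max\{k,l\}$. The pairs with $Y=y$, $\lceil a_Y\rceil=k$ and $\lceil b_Y\rceil=l$ lie in $A\times B$, where $A=\{F:P(y\mid F)\geq2^{-k}\}$ and $B=\{G:P(y\mid G)\geq2^{-l}\}$. We have $\mu(A)\leq2^kP(y)$ and $\nu(B)\leq2^lP(y)$. By (\ref{expand}), these pairs have probability at most $16P(y)^{1+\beta}2^{m+\beta(k+l-m)}$.

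If the quantity in the lemma exceeds $x$ for one of these pairs, then $P(y)\leq2^{3-x-k-l-\theta m}$. The bound is then $O\big(P(y)2^{-\beta x}2^{(1-\beta-\beta\theta)m}\big)$. Since $\beta(1+\theta)>1$, summing over $y,k,l$ shows that the quantity exceeds $x$ with probability $O(2^{-\beta x})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Suppose that $P$ satisfies (\ref{expand}) and is $\delta$-diffuse. We choose large integers $\Lambda\geq4$, $J$ and $L$, in this order, and finally a small $\delta$. Constants in $O_J(\cdot)$ may also depend on $\Lambda$ and $J$. The notation $o(\cdot)$ refers to $L\to\infty$, with $\delta$ sufficiently small in terms of $L$. We will construct a variable that contradicts Lemma \ref{pointwise}.

\medskip
\noindent\emph{Step 1: Zooming in.}
We define variables $\rho_0,\ldots,\rho_J$ and nested cells $R_0\supset\cdots\supset R_J$ containing $p$, where $\rho_j$ determines $R_j$. Let $R_0$ be the whole vertex set, and let $\rho_0=U_0$ be given by Lemma \ref{stable}(i) with parameter $\Lambda$.

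Given a value of $\rho_j$, we subdivide $R_j$ in $L$ rounds. In each round, every current cell $R$ of positive probability is divided by Lemma \ref{partition}. We use $r=2$, the distribution of $p$ given $\rho_j$ and $p\in R$, and the weights
$$w(C)=P\big(C\in\{F,G\}\mid\rho_j,\ p\in R\big)+P\big(C\in\{F,G\}\mid\rho_j\big).$$
Here $W=4$, so $\sum_Cw(C)\partial(C)=O(1)$ in each division. We end with a partition $\mathcal Z_j$ of $R_j$ into at most $10^L$ cells. Let $R_{j+1}$ be the one containing $p$. For each value of $(\rho_j,R_{j+1})$, let $U_{j+1}$ be given by Lemma \ref{stable}(i) with parameter $\Lambda$, and put $\rho_{j+1}=(\rho_j,R_{j+1},U_{j+1})$. Write $\rho=\rho_J$.

Each round at least halves the probability, unless only one pair is left. A single pair has probability at most $\delta$, so we always have
\begin{equation}\label{progress}
h_\rho\geq JL.
\end{equation}
By the first term of $w$, each division of a cell containing $p$ cuts $O(1)$ edges of $F$ and $G$ on average. So the expected number of pieces of $F$ and $G$ in $R_{j+1}$ is only $O(JL)$. By the second term, the expected number of their pieces in all cells of $\mathcal Z_j$ is $O(JL+10^L)$.

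Let $\Xi$ be the sum of the costs of the $U_j$, each conditioned on the data preceding it. Then $\Xi\leq H(\rho)/\Lambda$ and $\cost(\rho)\leq2JL\log10+\Xi$. Lemma \ref{pointwise} gives $H(\rho)\leq2\cost(\rho)+O(1)$. Hence
\begin{equation}\label{cheap}
H(\rho)\leq30JL\qquad\text{and}\qquad\Xi\leq30JL/\Lambda.
\end{equation}

So far the two colors have played the same role. We may therefore assume that the event $E=\{a_\rho\geq b_\rho\}$ has probability at least $1/2$. Let $P'=P_E$, and write $H'$ for entropy in $P'$. Note that $H'(U\mid V)\leq2H(U\mid V)$ for all variables $U,V$.

We will use the following remark twice. Suppose that $V$ has entropy $O_J(L)$, in $P$ or in $P'$, and that $q>0$ is chosen before $\delta$. Then with probability $1-o(1)$, conditioning on $V$ gives a $q$-diffuse system. Indeed, this holds for every value of probability at least $2\delta/q$, and the other values have total probability at most $O_J(L)/\log(q/2\delta)$.

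\medskip
\noindent\emph{Step 2: The reports of the red curve.}
By the remark and Markov's inequality, with probability $1-o(1)$ the system $P$ conditioned on $\rho_j$, together with $\mathcal Z_j$, satisfies the hypotheses of Lemma \ref{locate}. In that case let $\mathcal Q_j$ be the family it provides, and otherwise let $\mathcal Q_j=\emptyset$. Let $T_j$ be the set of cells of $\mathcal Q_j$ met by $F$. By Lemma \ref{vc}, $H(T_j\mid\rho_j)=O_J(L)$.

From $\rho_j$, $T_j$ and $G$ we can list at most $k$ cells that include $R_{j+1}$ with probability $1-o(1)$. So $H(R_{j+1}\mid\rho_j,T_j,G)=o(L)$. Let $G_j$ be the piece of $G$ in $R_{j+1}$ that contains $p$. Since $G$ has $O(JL)$ pieces there on average, Jensen's inequality gives
\begin{equation}\label{piece}
H(G_j\mid\rho_j,T_j,G)=o(L).
\end{equation}
Put $\chi_j=1$ if $P(R_{j+1}\mid\rho_j,F)\leq2^{-\sqrt L}$, and $\chi_j=0$ otherwise. The \emph{report} $\tau_j$ consists of $\chi_j$ and, only when $\chi_j=1$, of $T_j$.

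\begin{claim}\label{reports}
We have $H'(\tau_0,\ldots,\tau_{J-1}\mid\rho)\leq c'L+o(L)$, where $c'$ depends on $t$ and $\Lambda$ but not on $J$.
\end{claim}

For $z\in\mathcal Z_j$, let $T_j^z$ be the part of $T_j$ inside $z$, and let $T_j^{-z}$ be the rest. Given $\rho$, the cells of $\mathcal Q_j$ outside $R_{j+1}$ lie in $R_j\setminus R_{j+1}$. So these cells, taken over all $j$, are pairwise disjoint, and there are at most $J2^{cL}$ of them. By Lemma \ref{vc}, the joint entropy of the outer parts $T_j^{-R_{j+1}}$ given $\rho$ is at most $D\log(J2^{cL}+1)=DcL+o(L)$.

For the inner parts, let $\ell_z=-\log P(T_j^z\mid T_j^{-z},\rho_j)$. This is a nonnegative function of $(\rho_j,F)$, and the chain rule gives $\sum_z\mathbb E\,\ell_z\leq H(T_j\mid\rho_j)$. Given $\rho_j$ and $F$, the event that $\chi_j=1$ and $R_{j+1}=z$ has probability at most $2^{-\sqrt L}$. Entropy is at most cross-entropy, so the inner part of $\tau_j$, given $\rho$, $\chi_j$ and the outer part, has entropy at most
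$$\sum_z\mathbb E\big[\mathbf 1(\chi_j=1,\ R_{j+1}=z)\,\ell_z\big]\leq2^{-\sqrt L}H(T_j\mid\rho_j)=o(1).$$
The $\chi_j$ contribute at most $J$ bits. Passing to $H'$ proves the claim with $c'=2Dc$.

\medskip
\noindent\emph{Step 3: The refined variable.}
On $E$, we define $\sigma_0=\rho_0$, and then
$$V_j=(\sigma_j,\tau_j),\qquad\sigma_{j+1}=(V_j,Y_j,R_{j+1},U_{j+1}),$$
where $Y_j$ is as follows. If $\chi_j=0$, then $Y_j$ is constant. If $\chi_j=1$, we condition $P'$ on $V_j$ and regard the result as a system of pairs $(F,G_j)$, whose blue curves are pieces and whose marked points are unchanged. We let $Y_j$ be given by Lemma \ref{stable}(i) for this system, with parameter $\lambda$. Note that $\sigma_j$ determines $\rho_j$. Put
$$y_j=H'(Y_j\mid V_j),\qquad y_j^F=H'(Y_j\mid V_j,F),\qquad y_j^G=H'(Y_j\mid V_j,G).$$
By (\ref{piece}), conditioning on $G$ in place of $G_j$ changes the cost by $o(L)$, so
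\begin{equation}\label{paid}
y_j\geq\lambda(y_j^F+y_j^G)-o(L).
\end{equation}
Let $\sigma=\sigma_J$, with a new constant value outside $E$. Write $h=H'(\sigma)$, $a=H'(\sigma\mid F)$ and $b=H'(\sigma\mid G)$.

\medskip
\noindent\emph{Step 4: An upper bound on $h-a-b$.}
For any variable $V$, the $P'$-average of $-\log P(\sigma\mid V)$ exceeds $H'(\sigma\mid V)$ by the $P'$-average of $-\log P(E\mid V)$. By Jensen's inequality, this excess lies in $[0,1]$. So, up to an error of $1$, the $P'$-averages of $h_\sigma$, $a_\sigma$, $b_\sigma$ and $b_\sigma-b_\rho$ are $h$, $a$, $b$ and $H'(\sigma\mid\rho,G)$.

On $E$ we have $b_\rho\leq a_\rho\leq a_\sigma$ and $b_\rho\le b_\sigma$, and therefore $\max\{a_\sigma,b_\sigma\}\leq a_\sigma+(b_\sigma-b_\rho)$. By the chain rule and Claim \ref{reports},
$$H'(\sigma\mid\rho,G)\leq c'L+o(L)+\sum_jy_j^G.$$
Lemma \ref{pointwise}, applied to $\sigma$, now gives
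\begin{equation}\label{up}
h-a-b\leq\theta\Big(a+\sum_jy_j^G\Big)+c'L+o(L).
\end{equation}
Applied to $\rho$, it shows that the $P'$-average of $h_\rho$ is at most three times that of $a_\rho$, plus $O(1)$. With (\ref{progress}), this yields
\begin{equation}\label{big}
a\geq JL/3-O(1).
\end{equation}
The lemma also gives $h\leq(1+\theta)(a+b)+O(1)$. On the other hand, by (\ref{cheap}) and (\ref{paid}),
$$a+b\leq\sum_j(y_j^F+y_j^G)+O_J(L)\leq h/\lambda+O_J(L).$$
Since $1+\theta<\lambda$, it follows that $h=O_J(L)$.

\medskip
\noindent\emph{Step 5: A lower bound on $h-a-b$.}
Let $\Phi(V)=H'(V)-\lambda H'(V\mid F)-H'(V\mid G)$. When a variable $U$ is appended to $V$, the value of $\Phi$ decreases by at most $\lambda H'(U\mid V,F)$. We build $\sigma$ one component at a time.

The report $\tau_j$ is determined by $\rho_j$, $F$ and one bit, so it decreases $\Phi$ by at most $\lambda$. By (\ref{cheap}), the variables $U_j$ decrease $\Phi$ by at most $2\lambda\Xi=O(JL/\Lambda)$ in total. By (\ref{paid}), the variable $Y_j$ increases $\Phi$ by
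$$y_j-\lambda y_j^F-y_j^G\geq(\lambda-1)y_j^G-o(L).$$

It remains to append $R_{j+1}$. When $\chi_j=0$, it takes at most $2^{\sqrt L}$ values for given $\rho_j$ and $F$. When $\chi_j=1$, conditioning $P'$ on $(V_j,Y_j)$ gives a $\lambda$-stable system of pairs $(F,G_j)$. In it, $R_{j+1}$ is a function of the blue piece, and pieces in different cells are disjoint. Let $q$ be given by Lemma \ref{disjoint} for $\xi=1/\Lambda$. A biclique of red curves and blue pieces gives a biclique of whole curves, and $h=O_J(L)$. So by the remark in Step 1, these systems are $q$-diffuse outside an event of probability $o(1)$. In each $q$-diffuse one, $R_{j+1}$ lies in a list of at most $1/q$ cells with probability at least $1-1/\Lambda$. As there are at most $10^L$ cells in all,
$$H'(R_{j+1}\mid V_j,Y_j,F)\leq4L/\Lambda+o(L).$$

Adding up, $\Phi(\sigma)=h-\lambda a-b\geq(\lambda-1)\sum_jy_j^G-O(JL/\Lambda)-o(L)$. In other words,
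\begin{equation}\label{down}
h-a-b\geq(\lambda-1)\Big(a+\sum_jy_j^G\Big)-O(JL/\Lambda)-o(L).
\end{equation}
Combining (\ref{up}), (\ref{big}) and (\ref{down}), we obtain
$$(\lambda-1-\theta)JL/3\leq O(JL/\Lambda)+c'L+o(L).$$
This is false once $\Lambda$, then $J$, and then $L$ are sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Choose $1/2<\beta<\min\{1,1/2+\eps\}$, and represent the graph by a generic family. We first construct, greedily, a cover whose bicliques have $O(n^{1+\beta}\log n)$ vertices in total.

Let $S\neq\emptyset$ be the set of edges not yet covered. Color the curves red and blue so that at least half of $S$ is red--blue. Choose a red set $A_0$ and a blue set $B_0$ to maximize $|S_0|/v^{1+\beta}$, where $S_0$ is the set of edges of $S$ between them and $v=|A_0|+|B_0|$. Let $P$ be uniform on $S_0$, with arbitrary marked crossings.

By maximality, each of the $v$ curves has degree at least $|S_0|/v$ in $S_0$. Hence $|A|/v\leq\mu(A)$ and $|B|/v\leq\nu(B)$ for $A\subset A_0$ and $B\subset B_0$. Maximality also gives $P(A\times B)\leq((|A|+|B|)/v)^{1+\beta}$. If $|A|\geq|B|\geq1$, then splitting $A$ into at most $2|A|/|B|$ parts of size at most $|B|$ shows that
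$$P(A\times B)\leq\frac{2|A|}{|B|}\Big(\frac{2|B|}v\Big)^{1+\beta}\leq8\mu(A)\nu(B)^\beta.$$
The case $|B|\geq|A|$ is symmetric, so (\ref{expand}) holds. By Theorem \ref{dense}, some biclique with at most $v$ vertices covers at least $\delta|S_0|$ new edges. The number of new edges per vertex is at least
$$\delta|S_0|/v\geq\delta|S_0|/v^{1+\beta}\geq\delta|S|/(2n^{1+\beta}).$$
We add this biclique and repeat. The total number of vertices used is at most $2\delta^{-1}n^{1+\beta}\sum_{i\leq n^2}1/i$, as claimed.

Finally, we balance the cover. The \emph{load} of a vertex is the number of bicliques containing it. Given a probability distribution $w$ on the curves, replace each curve $C$ by $\lfloor nw(C)\rfloor+1$ disjoint parallel copies. This gives at most $2n$ curves and does not change $t$. Cover the new graph as above, and keep only a copy of least load of each curve. The result is a cover of the original graph whose $w$-average load is at most some $\ell=O(n^\beta\log n)$, independent of $w$.

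By the minimax theorem, there is a random cover in which every vertex has expected load at most $\ell$. Take $\lceil2\log n\rceil$ independent such covers, and delete from each the vertices whose load in it exceeds $4\ell$. Each edge remains covered in each of them with probability at least $1/2$. So with positive probability their union is a cover, and all loads in it are $O(n^\beta\log^2n)$.
\end{proof}

\section{Concluding remarks}\label{secrem}

Let $\gamma_t$ be the infimum of the numbers $\gamma$ for which there are $2^{O(n^\gamma)}$ labelled $n$-vertex string graphs of rank $t$. By \cite{FPS} and Theorems \ref{upper} and \ref{lower},
$$4/3\leq\gamma_1\leq\gamma_2\leq\cdots\leq3/2\qquad\text{and}\qquad\lim_{t\to\infty}\gamma_t=3/2.$$
The same holds for the exponent of the maximum number of touching pairs. Our method does not determine any individual $\gamma_t$, and for $t=1$ Kyn\v{c}l's bound is slightly stronger than Theorem \ref{upper}.

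Is $\gamma_t<3/2$ for every $t$? The incidence theorem of Pach and Sharir \cite{PS} suggests that it is: $n$ points and $n$ $t$-intersecting curves have $O(n^{3/2-1/(4t+2)})$ incidences.

Theorem \ref{cover} concerns the intersecting pairs. It would be interesting to know whether the disjoint pairs have an equally small biclique cover. Our proof follows a single crossing point, whereas a certificate of disjointness must account for every place where two curves come close.

The implicit constants in our upper bounds grow very quickly with $t$ and $1/\eps$. We do not know how fast $t$ may grow with $n$ before the number of string graphs of rank $t$ exceeds $2^{n^{3/2+o(1)}}$.

\end{document}
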